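\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\fk}{\mathfrak k}
\newcommand{\dd}{\mathrm d}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}

\title[Irreducibility of the energy representation]{Irreducibility of the energy representation\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the energy representation of a gauge group with compact semisimple structure group. We prove that it is irreducible whenever the base has dimension at least two, and we find all operators that intertwine two such representations. For surfaces this removes the restriction on the coupling in the theorems of Albeverio, H\o egh-Krohn and Testard and of Wallach, and settles the case that they left open.
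\end{abstract}

\maketitle

\section{Introduction and main result}\label{sec:intro}

\subsection{The energy representation}
Let $X$ be a second countable smooth manifold without boundary, of dimension $d$. Let $K$ be a compact semisimple Lie group, whose Lie algebra $\fk$ carries a fixed invariant inner product, and let $P\to X$ be a principal $K$-bundle. We write $\cG$ for the group of smooth gauge transformations of $P$ that equal the identity outside a compact set. If $P$ is trivial, then $\cG=C_c^\infty(X;K)$. A \emph{test section} is a smooth, compactly supported section of $\ad P$, and a \emph{test form} is such a section of $T^*X\otimes\ad P$.

By a \emph{weight} we mean a measurable, locally bounded field $\gamma$ of positive semidefinite, density-valued quadratic forms on $T^*X$. It defines a pairing of test forms, which in coordinates reads
\[
  (h,k)_\gamma:=\int\sum_{\mu,\nu}\gamma^{\mu\nu}(x)\,h_\mu(x)\cdot k_\nu(x)\,\dd x .
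\]
The classical example is $\|h\|_\gamma^2=\int_X|h|^2\rho\,\dd\mathrm{vol}$, with a Riemannian metric and a smooth function $\rho>0$, the coupling. Dividing out null forms and completing, we obtain a real Hilbert space $\cH$. The group $\cG$ acts orthogonally on $\cH$ by $V(g)h:=\Ad(g)h$. A smooth connection $\nabla$ on $P$ gives the cocycle $b(g):=(\nabla g)g^{-1}$. In a local trivialization, where $\nabla\xi=\dd\xi+[A,\xi]$, we have
\begin{equation}\label{eq:cocycle}
  b(g)=\dd g\,g^{-1}+A-\Ad(g)A .
\end{equation}

The \emph{energy representation} of $\cG$ acts on the symmetric Fock space $\cF$ over $\cH_\C$ by
\begin{equation}\label{eq:U}
  U_{\gamma,\nabla}(g):=W(b(g))\,\Gamma(V(g)).
\end{equation}
Here $W$ is the Weyl operator and $\Gamma$ is second quantization; see Section~\ref{sec:fock}. The name comes from the vacuum expectation of \eqref{eq:U}, which is $\exp(-\frac12\|b(g)\|_\gamma^2)$.

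\begin{theorem}\label{thm:main}
Let $d\ge2$. Then $U_{\gamma,\nabla}$ is irreducible for every weight $\gamma$ and every connection $\nabla$.
\end{theorem}

For $d=1$ and a classical weight the representation is reducible \cite{AHT}, so the hypothesis on $d$ is sharp. For $d\ge3$ and classical weights the theorem is known \cite{AHT,Wallach}. For $d=2$ it was proved in the same papers under the assumption that $\rho$ is small compared with the squared lengths of the roots of $\fk$. As far as we know, the two-dimensional case without this assumption has been open since then, even for $K=\mathrm{SU}(2)$, a flat torus and a constant $\rho$; see \cite{AHMTT,ADGV} for accounts of the subject.

We deduce Theorem~\ref{thm:main} from a description of all intertwiners. It takes no more work to allow an additional tensor factor. We call a unitary representation $\lambda$ of $\cG$ on a Hilbert space $E$ \emph{bounded} if $\lambda(\exp\xi)=\exp\dot\lambda(\xi)$ for all test sections $\xi$, where $\dot\lambda$ is real-linear and $\|\dot\lambda(\xi)\|\le C\|\xi\|_\infty$. The trivial representation is bounded, and so are finite tensor products of representations obtained by evaluating $g$ at a point.

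\begin{theorem}\label{thm:intertwiners}
Let $d\ge2$. Let $\gamma,\gamma'$ be weights, $\nabla,\nabla'$ connections and $\lambda,\lambda'$ bounded representations. Define the one-form $B$ by $\nabla'\xi=\nabla\xi+[B,\xi]$. If
\begin{equation}\label{eq:condition}
  \gamma=\gamma'\ \text{a.e.}\qquad\text{and}\qquad\|B\|_\gamma<\infty,
\end{equation}
then the bounded operators that intertwine $U_{\gamma,\nabla}\otimes\lambda$ with $U_{\gamma',\nabla'}\otimes\lambda'$ are exactly the operators
\[
  W(B)\otimes S,\qquad S\ \text{a bounded intertwiner of }\lambda\text{ with }\lambda' .
\]
If \eqref{eq:condition} fails, then the only bounded intertwiner is zero.
\end{theorem}

Theorem~\ref{thm:main} is the case where the two sets of data agree and $\lambda$ is trivial. We note two further consequences. On a closed surface, a classical weight is the same thing as a conformal structure together with a function $\rho>0$. By Theorem~\ref{thm:intertwiners}, this pair is a complete invariant of the energy representation. Moreover, tensoring an energy representation with an irreducible bounded representation preserves irreducibility in every dimension $d\ge2$.

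\subsection*{Background}
The representation \eqref{eq:U} goes back to Ismagilov \cite{Ismagilov}, Gelfand, Graev and Vershik \cite{GGV77}, and Albeverio and H\o egh-Krohn \cite{AH}. Ismagilov proved irreducibility for $K=\mathrm{SU}(2)$ and $d\ge5$. The theorem of Gelfand, Graev and Vershik, in its final form \cite{GGV81}, covers all compact semisimple groups and $d\ge4$. Albeverio, H\o egh-Krohn and Testard \cite{AHT} reached $d\ge3$, and $d=2$ under the condition on the roots mentioned above. Wallach \cite{Wallach} weakened that condition and also proved inequivalence results. Variants built on subbundles of the tangent bundle were introduced by Marion \cite{Marion}.

In one dimension the energy representation is equivalent to a regular representation on Wiener space, and it has a large commutant \cite{AHTV,ADGV}. Irreducibility on compact manifolds of every dimension is asserted in \cite{Shimada}. That assertion includes the circle, where the representation is reducible, and we make no use of it.

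The proofs in \cite{Ismagilov,GGV81,AHT,Wallach} restrict the representation to maps with values in a maximal torus, and show that certain spectral measures of this abelian group are mutually singular. For $d=2$ this amounts to detecting a logarithmic singularity of given strength that has been added to a Gaussian free field at a random point. Such detection is possible only beyond the threshold familiar from multiplicative chaos \cite{Kahane}, which explains the restriction on $\rho$. Our proof does not use abelian subgroups.

It uses instead rapid oscillation and averaging, a general theme taken from a recent paper of Frank and Ivanisvili \cite{FI} on distances between degree classes of Sobolev maps. Their \emph{oscillatory pinning} \cite[Proposition~5.5]{FI} has three steps. One superimposes rapidly oscillating small rotations on a slowly varying background. One averages a quadratic identity that holds along the oscillation. Finally, a spanning property of the rotations shows that the averaged identity determines the unknown. Our argument loosely resembles these steps, with an intertwining operator as the unknown.

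Two other ingredients are classical. The terms that survive our averaging are the contractions in the quantum It\^o table of Hudson and Parthasarathy \cite{HP}. The dimension enters through the divergence of $\sum|p|^{-2}$, which is the counterpart at high frequencies of the divergence behind the Mermin--Wagner theorem \cite{MW}.

\subsection*{Outline of the proof}
The easy half of Theorem~\ref{thm:intertwiners}, that the listed operators are intertwiners, is in Section~\ref{sec:explicit}. The converse occupies Sections~\ref{sec:linked}, \ref{sec:pinning} and~\ref{sec:proof}.

An intertwiner respects the currents $J(\xi)$ that generate the representation, and hence also their products. We take two infinitesimal rotations $\xi_p$ and $\eta_p$ that oscillate with frequencies $-p$ and $p$ and point in noncommuting directions $u,v\in\fk$. The product $J(\xi_p)J(\eta_p)$ contains a term of size $|p|$ that does not oscillate. This term is the Gaussian field $\Phi$, evaluated in the direction $[u,v]$.

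In \cite{FI} a single large frequency suffices, because Rellich's theorem controls the error. Here the error has size $|p|^2$, so it dominates the term we want. However, the errors at different frequencies are almost orthogonal. A weighted average over many frequencies therefore reduces the relative error to $(\sum|p|^{-2})^{-1/2}$, and this can be made arbitrarily small precisely when $d\ge2$. The result is Proposition~\ref{prop:pinning}.

Since brackets span $\fk$, the intertwiner respects the whole field $\Phi$, up to additive constants. In Section~\ref{sec:proof} we read off the weight and the connection from this fact. A second averaging then separates creation from annihilation operators, and these determine the intertwiner.

\section{Fock space and currents}\label{sec:fock}

We fix notation and recall some standard facts, for which we refer to \cite[Chapter~II]{Parthasarathy}. The pairing $(\cdot,\cdot)=(\cdot,\cdot)_\gamma$ is extended complex \emph{bilinearly} to $\cH_\C$. Hermitian inner products are written $\langle\cdot,\cdot\rangle$ and are linear in the second argument. Invariance of the inner product on $\fk$ gives
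\begin{equation}\label{eq:antisym}
  ([\xi,h],k)=-(h,[\xi,k]).
\end{equation}
The pairing also makes sense if one entry is a test form and the other an arbitrary smooth form.

We have $\cF=\bigoplus_{n\ge0}\cF_n$, where $\cF_n$ is the $n$-th symmetric tensor power of $\cH_\C$ and $\cF_0=\C\Omega$. For $h\in\cH_\C$ put
\[
  a^+(h)\psi:=\sqrt{n+1}\,\operatorname{Sym}(h\otimes\psi)\quad(\psi\in\cF_n),
  \qquad a^-(h):=a^+(\bar h)^*,
\]
and
\[
  \Phi(h):=a^+(h)+a^-(h).
\]
These operators are linear in $h$. Creation operators commute with each other, as do annihilation operators, and $[a^-(h),a^+(k)]=(h,k)$.

For $k\in\cH$, the closure of $a^+(k)-a^-(k)$ is skew-adjoint, and $W(k)$ is its exponential. For an orthogonal operator $V$ on $\cH$, the operator $\Gamma(V)$ acts on $\cF_n$ as $V^{\otimes n}$. For $k,k'\in\cH$,
\begin{equation}\label{eq:weyl}
\begin{gathered}
  W(k)W(k')=W(k+k'),\qquad \Gamma(V)W(k)=W(Vk)\Gamma(V),\\
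  \langle\Omega,W(k)\Omega\rangle=e^{-\|k\|^2/2},
\end{gathered}
\end{equation}
and, for $\psi\in\cF_n$,
\begin{equation}\label{eq:shift}
  W(k)a^\pm(h)\psi=\bigl(a^\pm(h)-(k,h)\bigr)W(k)\psi .
\end{equation}
By \eqref{eq:weyl} and the identity $b(gg')=b(g)+V(g)b(g')$, formula \eqref{eq:U} defines a unitary representation.

Now let $\lambda$ be a bounded representation on $E$, and set
\[
  \cD_n:=\bigoplus_{m\le n}\cF_m\otimes E,\qquad \cD:=\bigcup_{n}\cD_n .
\]
An operator $R:\cD\to\cD$ has \emph{width} at most $r$ if it maps each $\cF_n\otimes E$ boundedly into $\bigoplus_{|m-n|\le r}\cF_m\otimes E$. The operators of finite width form a $*$-algebra. Let $\|R\|_n$ be the norm of $R$ restricted to $\cD_n$. We write $R_N\to R$ if the widths are uniformly bounded and $\|R_N-R\|_n\to0$ for every $n$. Since $\|R^*\|_n\le\|R\|_{n+r}$ for $R$ of width at most $r$, it then follows that $R_N^*\to R^*$.

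We write $a^\pm(h)$ also for $a^\pm(h)\otimes1$. For a test section $\xi$, let $\dd\Gamma(\ad\xi)$ act on $\cF_n$ as the sum of the actions of $\ad\xi$ on the $n$ factors. Define
\begin{equation}\label{eq:J}
\begin{aligned}
  \Lambda(\xi)&:=\dd\Gamma(\ad\xi)\otimes1+1\otimes\dot\lambda(\xi),\\
  J(\xi)&:=a^+(\nabla\xi)-a^-(\nabla\xi)+\Lambda(\xi),
\end{aligned}
\end{equation}
and extend both maps complex linearly in $\xi$. These operators have width at most one, and $J(\xi)^*=-J(\xi)$ for real $\xi$. We have
\begin{equation}\label{eq:bounds}
  \|a^\pm(h)\|_n\le\sqrt{n+1}\,\|h\|,\qquad\|\Lambda(\xi)\|_n\le C_n\|\xi\|_\infty .
\end{equation}
The definitions give $[\Lambda(\xi),a^+(h)]=a^+([\xi,h])$. Taking adjoints for real $\xi$ and $h$ and extending linearly gives the same relation for $a^-$. Hence
\begin{align}
  [\Lambda(\xi),a^\pm(h)]&=a^\pm([\xi,h]),\label{eq:commL}\\
  [J(\xi),a^\pm(h)]&=a^\pm([\xi,h])-(\nabla\xi,h).\label{eq:commJ}
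\end{align}

\begin{lemma}[Currents are generators]\label{lem:generator}
For every real test section $\xi$ and every $\psi\in\cD$,
\[
  \frac{\dd}{\dd t}\Big|_{t=0}(U_{\gamma,\nabla}\otimes\lambda)(\exp t\xi)\,\psi=J(\xi)\psi
\]
in the norm of $\cF\otimes E$.
\end{lemma}

\begin{proof}
Let $\psi\in\cD_n$. The vector to be differentiated is $W(b(\exp t\xi))e^{t\Lambda(\xi)}\psi$, and $\Lambda(\xi)$ is a bounded operator on $\cD_n$. By \eqref{eq:cocycle}, $b(\exp t\xi)=t\nabla\xi+O(t^2)$ uniformly and with support in a fixed compact set, hence also in $\cH$. For $k\in\cH$ put $Y:=a^+(k)-a^-(k)$. Taylor's formula for the group $s\mapsto W(sk)$ and \eqref{eq:bounds} give
\[
  \|W(k)\phi-\phi-Y\phi\|\le\tfrac12\|Y^2\phi\|\le C_n\|k\|^2\|\phi\|,\qquad\phi\in\cD_n .
\]
Apply this with $k=b(\exp t\xi)$ and $\phi=e^{t\Lambda(\xi)}\psi$.
\end{proof}

\section{The explicit intertwiners}\label{sec:explicit}

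This short section contains the direction of Theorem~\ref{thm:intertwiners} that holds in every dimension. A smooth form $B$ with $\|B\|_\gamma<\infty$ is regarded as an element of $\cH$, namely as the limit of $\chi_jB$ for cutoff functions $0\le\chi_j\le1$ that tend to $1$ pointwise.

\begin{proposition}[Change of connection]\label{prop:explicit}
Assume \eqref{eq:condition} and let $S:E\to E'$ be bounded. Then $W(B)\otimes S$ intertwines $U_{\gamma,\nabla}\otimes\lambda$ with $U_{\gamma,\nabla'}\otimes\lambda'$ if and only if $S$ intertwines $\lambda$ with $\lambda'$.
\end{proposition}

\begin{proof}
By \eqref{eq:cocycle}, the cocycle of $\nabla'$ is $b'(g)=b(g)+B-V(g)B$. Thus \eqref{eq:weyl} gives
\[
  W(B)U_{\gamma,\nabla}(g)=W(B+b(g))\Gamma(V(g))=U_{\gamma,\nabla'}(g)W(B).
\]
Denote this unitary operator by $Z$. The intertwining relation for $W(B)\otimes S$ at $g$ reads $Z\otimes S\lambda(g)=Z\otimes\lambda'(g)S$, which is equivalent to $S\lambda(g)=\lambda'(g)S$.
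\end{proof}

\section{Linked pairs and the vacuum}\label{sec:linked}

We now consider two sets of data, and mark the objects belonging to the second one with a prime. An intertwiner need not map $\cD$ into $\cD'$, so we express commutation in a weak form. Let $T:\cF\otimes E\to\cF'\otimes E'$ be bounded, and let $R$, $R'$ be operators of finite width on $\cD$, $\cD'$. We say that $R$ and $R'$ are \emph{linked} by $T$, and write $R\sim R'$, if
\[
  \langle\psi',TR\psi\rangle=\langle R'^*\psi',T\psi\rangle
  \qquad\text{for all }\psi\in\cD,\ \psi'\in\cD' .
\]

\begin{lemma}[Calculus of linked pairs]\label{lem:linked}
Let $T\ne0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The linked pairs form a complex algebra that contains $(1,1)$.
\item If $R\sim R'+s$ and $R\sim R'+t$ with $s,t\in\C$, then $s=t$.
\item Suppose that $R_N\sim R_N'$, and that $R_N+s_N\to R$ and $R_N'+s_N'\to R'$ for some scalars $s_N,s_N'$. Then $R\sim R'+s$ for some $s\in\C$.
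\item If $T$ intertwines $U_{\gamma,\nabla}\otimes\lambda$ with $U_{\gamma',\nabla'}\otimes\lambda'$, then $J(\xi)\sim J'(\xi)$ for every complex test section $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) only products need a comment. If $R_1\sim R_1'$ and $R_2\sim R_2'$, then the invariance of $\cD$ and $\cD'$ gives
\[
  \langle\psi',TR_1R_2\psi\rangle=\langle R_1'^*\psi',TR_2\psi\rangle=\langle R_2'^*R_1'^*\psi',T\psi\rangle .
\]

Since $T\neq0$, there are $\psi\in\cD$ and $\psi'\in\cD'$ with $\langle\psi',T\psi\rangle\ne0$. This proves (ii).

For (iii), we have for all $\psi\in\cD$ and $\psi'\in\cD'$
\[
  \langle\psi',T(R_N+s_N)\psi\rangle
  =\langle(R_N'+s_N')^*\psi',T\psi\rangle+(s_N-s_N')\langle\psi',T\psi\rangle .
\]
The left side and the first term on the right converge. Taking $\psi,\psi'$ as in the proof of (ii), we see that $s_N-s_N'$ has a limit $s$. Now let $N\to\infty$ for arbitrary $\psi,\psi'$.

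For (iv), let $\xi$ be real and differentiate
\[
  \langle\psi',T(U_{\gamma,\nabla}\otimes\lambda)(\exp t\xi)\psi\rangle
  =\langle(U_{\gamma',\nabla'}\otimes\lambda')(\exp(-t\xi))\psi',T\psi\rangle
\]
at $t=0$, using Lemma~\ref{lem:generator} and $J'(\xi)^*=-J'(\xi)$. Complex $\xi$ follow by linearity.
\end{proof}

The next statement is a version of the irreducibility of the Fock representation.

\begin{proposition}[Rigidity of the vacuum]\label{prop:vacuum}
Assume that $\gamma=\gamma'$ a.e., that $B$ is a smooth $\ad P$-valued one-form and that $T\ne0$. If
\begin{equation}\label{eq:apm}
  a^+(h)\sim a^+(h)-(B,h)\qquad\text{and}\qquad a^-(h)\sim a^-(h)-(B,h)
\end{equation}
for all real test forms $h$, then $\|B\|_\gamma<\infty$ and $T=W(B)\otimes S$ for some bounded $S:E\to E'$.
\end{proposition}

\begin{proof}
Written out, \eqref{eq:apm} says that
\begin{align}
  \langle\psi',Ta^+(h)\psi\rangle&=\langle(a^-(h)-(B,h))\psi',T\psi\rangle,\label{eq:rec1}\\
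  \langle a^+(h)\psi',T\psi\rangle&=\langle\psi',T(a^-(h)+(B,h))\psi\rangle .\label{eq:rec2}
\end{align}
Let $T_{mn}$ be the block of $T$ from $\cF_n\otimes E$ to $\cF_m\otimes E'$. The vectors $a^+(h)\psi$ with $\psi\in\cF_n\otimes E$ span a dense subspace of $\cF_{n+1}\otimes E$, and likewise for $E'$. Hence \eqref{eq:rec1} determines $T_{m,n+1}$ from $T_{mn}$ and $T_{m-1,n}$, while \eqref{eq:rec2} determines $T_{m+1,n}$ from $T_{mn}$ and $T_{m,n-1}$. Here blocks with a negative index are zero. By induction on $m+n$, a bounded operator that satisfies \eqref{eq:rec1} and \eqref{eq:rec2} vanishes as soon as its $00$-block vanishes.

In particular $T_{00}\ne0$, so there are $w\in E$ and $w'\in E'$ with $\langle w',T_{00}w\rangle=1$. Taking $\psi=\Omega\otimes w$ and $\psi'=\Omega\otimes w'$ in \eqref{eq:rec2}, we find
\[
  |(B,h)|=|\langle h\otimes w',T(\Omega\otimes w)\rangle|\le C\|h\| .
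\]
For a cutoff function $0\le\chi\le1$, the choice $h=\chi^2B$ gives $\|\chi B\|^2\le C\|\chi B\|$. By Fatou's lemma, $\|B\|\le C$.

Put $S:=e^{\|B\|^2/2}T_{00}$. By \eqref{eq:shift}, the operator $W(B)\otimes S$ satisfies \eqref{eq:rec1} and \eqref{eq:rec2}. By \eqref{eq:weyl}, its $00$-block is $T_{00}$. Therefore $T-W(B)\otimes S=0$.
\end{proof}

\section{Pinning by oscillating gauge transformations}\label{sec:pinning}

In this section we approximate field operators by quadratic expressions in rapidly oscillating currents. We assume throughout that $d\ge2$.

\subsection{A spanning family of brackets}
A \emph{cube} is a chart of $X$ with image $Q:=(-\pi,\pi)^d$, together with a trivialization of $P$ over it. We call a test form \emph{elementary} if, in some cube, it can be written as
\begin{equation}\label{eq:elementary}
  h=\varphi\,\dd x_1\otimes[u,v],\qquad\varphi\in C_c^\infty(Q;\mathbb R),\quad u,v\in\fk .
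\end{equation}
Given \eqref{eq:elementary}, we fix a real function $\chi\in C_c^\infty(Q)$ that equals $1$ near the support of $\varphi$.

\begin{lemma}[Spanning]\label{lem:span}
Each of the following families spans the space of real test forms:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the elementary forms;
\item the forms $[\xi,k]$, with a real test section $\xi$ and a real test form $k$;
\item the forms $\dd f\otimes\xi$, with $f\in C_c^\infty(X;\mathbb R)$ and a real test section $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use a partition of unity, the freedom to permute coordinates, and the identity $[\fk,\fk]=\fk$, which holds since $\fk$ is semisimple. The other two claims follow from (i), because the form \eqref{eq:elementary} equals both $[\chi u,\varphi\,\dd x_1\otimes v]$ and $\dd(\chi x_1)\otimes\varphi[u,v]$.
\end{proof}

\subsection{Averaging over frequencies}
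For an integer $N\ge2$, let
\[
  Z_N:=\{p\in\Z^d:N\le|p|\le N^2\},\qquad
  L_N:=\sum_{p\in Z_N}\frac{p_1^2}{|p|^4},\qquad
  c_p:=\frac{-i\,p_1}{L_N|p|^4}.
\]
The dependence of $c_p$ on $N$ is suppressed. From now on, $\sum_p$ denotes the sum over $Z_N$, and all limits are taken as $N\to\infty$.

\begin{lemma}[The coefficients]\label{lem:coefficients}
We have $L_N\to\infty$ and
\begin{gather}
  \sum_pc_p=0,\qquad\sum_p i\,c_p\,p=(1,0,\dots,0),\label{eq:moments}\\
  \sum_p|c_p|^2|p|^4=\frac1{L_N},\qquad\sum_p|c_p|\le\frac dN .\label{eq:small}
\end{gather}
\end{lemma}

\begin{proof}
The set $Z_N$ is invariant under sign changes and permutations of the coordinates. The sign changes give \eqref{eq:moments}. The permutations give $L_N=d^{-1}\sum_p|p|^{-2}$. Since $d\ge2$, comparison with $\int_N^{N^2}r^{d-3}\,\dd r$ shows that $L_N\ge c\log N$ for large $N$, with $c>0$. The identity in \eqref{eq:small} follows from the definitions, and the inequality follows from $|c_p|\le|p|^{-2}/(NL_N)$.
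\end{proof}

This is the only place where the dimension is used. For $d=1$ one has $L_N\to0$.

Fix a cube. By a \emph{wave family} we mean a family of complex test forms
\[
  k_p=e^{\pm ip\cdot x}\Bigl(k^0+\sum_{\nu=1}^dp_\nu k^\nu\Bigr),\qquad p\in\Z^d\setminus\{0\},
\]
where the sign is fixed and $k^0,\dots,k^d$ are complex test forms with compact support in the cube. The complex conjugate of a wave family is again a wave family.

\begin{lemma}[Normally ordered terms average out]\label{lem:averaging}
Let $(k_p)$ be a wave family. Let $R_p$ be operators of width at most one such that $\|R_p\|_n\le C_n|p|$ for all $n$ and $p$. Then
\begin{equation}\label{eq:normal}
  \sum_pc_p\,a^+(k_p)R_p\to0\qquad\text{and}\qquad\sum_pc_p\,R_p\,a^-(k_p)\to0 .
\end{equation}
Moreover, for every smooth $\ad P$-valued one-form $B$,
\begin{equation}\label{eq:scalar}
  \sum_pc_p\,(B,k_p)\,R_p\to0 .
\end{equation}
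\end{lemma}

\begin{proof}
The weight and the forms $k^\nu$ are bounded on the supports involved. Parseval's identity on $Q$, applied to each of the $d+1$ terms of $k_p$, therefore gives
\begin{equation}\label{eq:bessel}
  \Bigl\|\sum_pz_pk_p\Bigr\|\le C\Bigl(\sum_p|p|^2|z_p|^2\Bigr)^{1/2}
\end{equation}
for all scalars $z_p$, with $C$ independent of $N$. The norm of an operator between Hilbert spaces does not change when it is tensored with an identity. Hence \eqref{eq:bessel} remains true for $\sum_pk_p\otimes\psi_p$ with vectors $\psi_p$ in place of the scalars $z_p$. Symmetrization is a contraction, so
\[
  \Bigl\|\sum_pa^+(k_p)\psi_p\Bigr\|\le C\sqrt{n+2}\,\Bigl(\sum_p|p|^2\|\psi_p\|^2\Bigr)^{1/2},\qquad\psi_p\in\cD_{n+1}.
\]
We take $\psi_p=c_pR_p\psi$ with $\psi\in\cD_n$ and use \eqref{eq:small}. This yields
\[
  \Bigl\|\sum_pc_p\,a^+(k_p)R_p\Bigr\|_n\le C_n'\Bigl(\sum_p|c_p|^2|p|^4\Bigr)^{1/2}=C_n'L_N^{-1/2}\to0 .
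\]
The adjoint of the second sum in \eqref{eq:normal} is $\sum_p\overline{c_p}\,a^+(\overline{k_p})R_p^*$, and the same estimate applies to it.

In \eqref{eq:scalar} we may multiply $B$ by a cutoff function, and so assume that $B\in\cH$. The inequality dual to \eqref{eq:bessel} is $\sum_p|p|^{-2}|(B,k_p)|^2\le C^2\|B\|^2$. By the Cauchy--Schwarz inequality and \eqref{eq:small},
\[
  \sum_p|c_p|\,|(B,k_p)|\,\|R_p\|_n\le C_nC\|B\|\,L_N^{-1/2}\to0 .\qedhere
\]
\end{proof}

\subsection{Recovering the field from the currents}
To the elementary form \eqref{eq:elementary} we attach the oscillating test sections
\begin{equation}\label{eq:waves}
  \xi_p:=e^{-ip\cdot x}\varphi\,u,\qquad\eta_p:=e^{ip\cdot x}\chi\,v .
\end{equation}
It will matter that neither these sections nor the coefficients $c_p$ depend on $\gamma$, $\nabla$ or $\lambda$. Below, $\dd\eta_p$ denotes the ordinary differential in the trivialization of the cube.

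\begin{proposition}[Pinning]\label{prop:pinning}
Let $h$ be the elementary form \eqref{eq:elementary}. For every choice of $\gamma$, $\nabla$ and $\lambda$ there are scalars $s_N$ and $t_N$ such that
\begin{align}
  \sum_pc_p\,J(\xi_p)J(\eta_p)+s_N&\to\Phi(h),\label{eq:pin1}\\
  \sum_pc_p\,J(\xi_p)\Phi(\dd\eta_p)+t_N&\to a^+(h).\label{eq:pin2}
\end{align}
\end{proposition}

\begin{proof}
Writing $p\cdot\dd x=\sum_\nu p_\nu\,\dd x_\nu$, we have
\begin{align*}
  \nabla\xi_p&=e^{-ip\cdot x}\bigl(-i\varphi\,(p\cdot\dd x)\otimes u+\nabla(\varphi u)\bigr),\\
  \nabla\eta_p&=e^{ip\cdot x}\bigl(i\chi\,(p\cdot\dd x)\otimes v+\nabla(\chi v)\bigr),
\end{align*}
and the second formula also holds with $\dd$ in place of $\nabla$. Thus $(\nabla\xi_p)$, $(\nabla\eta_p)$ and $(\dd\eta_p)$ are wave families. By \eqref{eq:bounds}, each of the families $J(\xi_p)$ and $\Lambda(\eta_p)$ can serve as $R_p$ in Lemma~\ref{lem:averaging}.

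Let $(k_p)$ be either $(\nabla\eta_p)$ or $(\dd\eta_p)$. In the brackets $[\xi_p,k_p]$ and $[\eta_p,\nabla\xi_p]$ the exponentials cancel. Since $\chi\varphi=\varphi$, each of these brackets equals $i\varphi\,(p\cdot\dd x)\otimes[u,v]$ plus a form that does not depend on $p$. By \eqref{eq:moments},
\begin{equation}\label{eq:resonance}
  \sum_pc_p\,[\xi_p,k_p]=\sum_pc_p\,[\eta_p,\nabla\xi_p]=h .
\end{equation}

We now compute three limits. First, \eqref{eq:commJ} gives
\[
  J(\xi_p)a^+(k_p)=a^+(k_p)J(\xi_p)+a^+([\xi_p,k_p])-(\nabla\xi_p,k_p).
\]
Together with \eqref{eq:normal} and \eqref{eq:resonance}, this shows that
\begin{equation}\label{eq:limA}
  \sum_pc_p\,J(\xi_p)a^+(k_p)+\sum_pc_p\,(\nabla\xi_p,k_p)\to a^+(h).
\end{equation}
Second, \eqref{eq:normal} gives directly
\begin{equation}\label{eq:limB}
  \sum_pc_p\,J(\xi_p)a^-(k_p)\to0 .
\end{equation}
Third, by \eqref{eq:J} and \eqref{eq:commL},
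\begin{align*}
  J(\xi_p)\Lambda(\eta_p)={}&a^+(\nabla\xi_p)\Lambda(\eta_p)-\Lambda(\eta_p)a^-(\nabla\xi_p)\\
  &+\Lambda(\xi_p)\Lambda(\eta_p)+a^-([\eta_p,\nabla\xi_p]).
\end{align*}
Multiply by $c_p$ and sum. The first two sums tend to zero by \eqref{eq:normal}. The third tends to zero by \eqref{eq:bounds}, since $\sum_p|c_p|\to0$. The fourth equals $a^-(h)$ by \eqref{eq:resonance}. Hence
\begin{equation}\label{eq:limC}
  \sum_pc_p\,J(\xi_p)\Lambda(\eta_p)\to a^-(h).
\end{equation}

For $k_p=\nabla\eta_p$, subtracting \eqref{eq:limB} from \eqref{eq:limA} and adding \eqref{eq:limC} gives \eqref{eq:pin1}. For $k_p=\dd\eta_p$, adding \eqref{eq:limA} and \eqref{eq:limB} gives \eqref{eq:pin2}.
\end{proof}

\section{Proof of the classification of intertwiners}\label{sec:proof}

Let $d\ge2$, and let $T\ne0$ be a bounded operator that intertwines $U_{\gamma,\nabla}\otimes\lambda$ with $U_{\gamma',\nabla'}\otimes\lambda'$. In view of Proposition~\ref{prop:explicit}, it remains to show that \eqref{eq:condition} holds and that $T$ has the form $W(B)\otimes S$. In this section, $\sim$ always refers to $T$.

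\subsection{Identifying the weight and the connection}
Let $h$ be elementary and let $\xi_p,\eta_p$ be as in \eqref{eq:waves}. By Lemma~\ref{lem:linked}(i) and (iv),
\[
  \sum_pc_p\,J(\xi_p)J(\eta_p)\sim\sum_pc_p\,J'(\xi_p)J'(\eta_p).
\]
We apply \eqref{eq:pin1} on both sides. By Lemma~\ref{lem:linked}(iii), there is a scalar $\ell(h)$ such that
\begin{equation}\label{eq:ell}
  \Phi(h)\sim\Phi'(h)+\ell(h).
\end{equation}
By Lemma~\ref{lem:span}(i), such a scalar exists for every complex test form $h$. By Lemma~\ref{lem:linked}(ii) it is unique, so $\ell$ is linear.

Let $\xi$ be a test section and $k$ a test form. Commutators of linked pairs are linked, so \eqref{eq:commJ} and \eqref{eq:ell} give
\[
  \Phi([\xi,k])-2(\nabla\xi,k)_\gamma\sim\Phi'([\xi,k])-2(\nabla'\xi,k)_{\gamma'} .
\]
By the uniqueness of $\ell$,
\begin{equation}\label{eq:ell-bracket}
  \ell([\xi,k])=2(\nabla\xi,k)_\gamma-2(\nabla'\xi,k)_{\gamma'} .
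\end{equation}
For $f\in C_c^\infty(X)$, the pairs $(f\xi,k)$ and $(\xi,fk)$ have the same bracket. We insert both into \eqref{eq:ell-bracket}, subtract, and use the Leibniz rule. The result is
\[
  (\dd f\otimes\xi,k)_\gamma=(\dd f\otimes\xi,k)_{\gamma'} .
\]
By Lemma~\ref{lem:span}(iii), the two pairings agree on all test forms. Therefore $\gamma=\gamma'$ a.e., and we may drop the primes on $\cF$, $a^\pm$ and $\Phi$.

Since $\nabla'\xi-\nabla\xi=-[\xi,B]$, we obtain from \eqref{eq:antisym}
\begin{equation}\label{eq:difference}
  (\nabla\xi,k)-(\nabla'\xi,k)=([\xi,B],k)=-(B,[\xi,k]).
\end{equation}
By \eqref{eq:ell-bracket} and Lemma~\ref{lem:span}(ii), it follows that $\ell=-2(B,\cdot)$. Thus
\begin{equation}\label{eq:Phi-linked}
  \Phi(h)\sim\Phi(h)-2(B,h)\qquad\text{for all complex test forms }h .
\end{equation}

\subsection{Separating creation from annihilation}
Let $h$ again be elementary. By \eqref{eq:Phi-linked} and Lemma~\ref{lem:linked}(i) and (iv),
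\[
  \sum_pc_p\,J(\xi_p)\Phi(\dd\eta_p)
  \sim\sum_pc_p\,J'(\xi_p)\Phi(\dd\eta_p)-2\sum_pc_p\,(B,\dd\eta_p)\,J'(\xi_p).
\]
The last sum tends to zero by \eqref{eq:scalar}, and \eqref{eq:pin2} applies to the other two. By Lemma~\ref{lem:linked}(iii), there is a scalar $m(h)$ such that
\[
  a^+(h)\sim a^+(h)+m(h).
\]
As before, $m$ extends to a uniquely determined linear functional on all test forms. Taking commutators with $J(\xi)\sim J'(\xi)$ and using \eqref{eq:commJ} and \eqref{eq:difference}, we get
\[
  m([\xi,k])=(\nabla\xi,k)-(\nabla'\xi,k)=-(B,[\xi,k]).
\]
Hence $m=-(B,\cdot)$ by Lemma~\ref{lem:span}(ii). This is the first relation in \eqref{eq:apm}. Subtracting it from \eqref{eq:Phi-linked} gives the second.

Proposition~\ref{prop:vacuum} now shows that $\|B\|_\gamma<\infty$ and $T=W(B)\otimes S$. By Proposition~\ref{prop:explicit}, $S$ intertwines $\lambda$ with $\lambda'$. This completes the proof of Theorem~\ref{thm:intertwiners}.

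Finally, take $\gamma'=\gamma$, $\nabla'=\nabla$ and trivial representations $\lambda$ and $\lambda'$ on $\C$. Then $B=0$, so every bounded operator that commutes with $U_{\gamma,\nabla}(\cG)$ is a scalar. This proves Theorem~\ref{thm:main}.\qed

\end{document}
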